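# Every smooth damping on a torus gives almost $1/t$ decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on the torus $\mathbb T^d$, in any dimension, the damped wave equation is stable at rate $t^{-\alpha}$ for every $\alpha<1$ whenever the damping is smooth, nonnegative and not identically zero. No invariance, geometric condition or condition on how the damping vanishes is needed. The range $\alpha<1$ is optimal. This answers a question of Anantharaman and Léautaud, and is new also for $d=2$. The same result holds on the Bunimovich stadium with damped wings.

## 1. Introduction

Let $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$ and let $W\ge0$ be bounded. The equation
$$\partial_t^2u-\Delta u+W\partial_tu=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),\tag{1.1}$$
is *stable at rate $t^{-\alpha}$* if all solutions satisfy
$$\|\nabla u(t)\|_{L^2}+\|\partial_tu(t)\|_{L^2}\le Ct^{-\alpha}\big(\|u_0\|_{H^2}+\|u_1\|_{H^1}\big).$$

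### Previous results

Anantharaman and Léautaud [AL] proved the rate $t^{-1/2}$ whenever $W\ge c>0$ on an open set. On $\mathbb T^2$ they showed that no rate faster than $t^{-1}$ holds if some geodesic misses $\operatorname{supp}W$. Also on $\mathbb T^2$, they obtained the rate $t^{-\beta/(\beta+4)}$ for sufficiently regular $W$ satisfying
$$|\nabla W|\le CW^{1-1/\beta}\tag{1.2}$$
with $\beta$ large. Two problems were left open.

* **Higher dimensions.** Question 5 in the list of open problems in [AL] asks whether their theorem has an analogue for general smooth dampings on $\mathbb T^d$, $d\ge3$. Their method covers only dampings invariant in $d-1$ directions.
* **Arbitrary smooth dampings.** Smoothness gives (1.2) only with $\beta=2$. The case of dampings vanishing like $e^{-1/x}\sin^2(1/x)$ is singled out as open in [AL]. Burq and Hitrik [BH] had earlier asked whether the almost $1/t$ rate holds in general on partially rectangular domains.

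For $W=(|x_1|-\sigma)_+^\beta$, Kleinhenz [K1] proved the rate $t^{-(\beta+2)/(\beta+4)}$ and showed that the exponent cannot exceed $(\beta+2)/(\beta+3)$. Datchev and Kleinhenz [DK] attained the latter exponent.

Finer results for non-invariant dampings are in [S, K3, DKP]. They concern $\mathbb T^2$ and assume (1.2) with $\beta\ge4$, along with further derivative bounds. Dampings vanishing only on a subtorus are treated in [LL].

For a smooth damping with no condition on its vanishing, the best rates I know of are:

* $t^{-4/5+\delta}$ on $\mathbb T^2$, if $W$ is invariant in one direction [K2];
* $o(t^{-1/2})$ on $\mathbb T^2$ in general [De];
* $t^{-1/2}$ on $\mathbb T^d$, $d\ge3$, and on the stadium [AL].

### New results

**Theorem 1.** *Let $0\le W_0\in C^\infty(\mathbb T^d)$, $W_0\not\equiv0$. Let $W$ be measurable with $C^{-1}W_0\le W\le CW_0$. For every $\delta>0$ and all large $q$,*
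$$\|(-\Delta-q^2+iqW)^{-1}\|_{L^2\to L^2}\le C_\delta\, q^\delta .$$
*Hence (1.1) is stable at rate $t^{-\alpha}$ for every $\alpha<1$. For each $d\ge2$ there are smooth nonzero $W\geq 0$ for which the rate $t^{-1}$ fails.*

**Theorem 2.** *Let $M\subset\mathbb R^2$ be a bounded connected $C^{1,1}$ domain containing a rectangle $\mathcal R=(0,L)\times(0,H)$ whose horizontal sides lie in $\partial M$. Let $0\le W\in C^\infty(\overline M)$ be positive on $\overline{M\setminus\mathcal R}$ and on the closed vertical sides of $\mathcal R$. Then (1.1) with Dirichlet conditions is stable at rate $t^{-\alpha}$ for every $\alpha<1$.*

The simplest form of the method also gives a result at low regularity.

**Theorem 3.** *Let $\beta>0$. Let $W\ge0$ be measurable on $\mathbb T^d$, not identically zero, with*
$$W(x)\le C_0\big(W(y)+\operatorname{dist}(x,y)^\beta\big)\quad\text{for all }x,y.\tag{1.3}$$
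*Then (1.1) is stable at rate $t^{-\alpha}$ for every $\alpha<\frac{\beta+2}{\beta+4}$.*

Condition (1.3) holds if $W$ is $\beta$-Hölder with $\beta\le1$, if $W\in C^1$ satisfies (1.2), or if $W$ is comparable to $\operatorname{dist}(\cdot,F)^\beta$ for a closed set $F$. So every nonzero Hölder damping improves on $t^{-1/2}$ by a power. I do not claim that the exponent in Theorem 3 is sharp; under stronger hypotheses on $\mathbb T^2$, [DK, K3] give better ones.

### Method

The starting point is the decay argument of [K1], which refines [BH]. One cuts the damping at a frequency-dependent level. Above that level, dissipation controls the solution. Below it, the damping is a small source in a Schrödinger observability estimate. The level in [K1] is $q^{-\beta/(\beta+2)}$, corresponding to a boundary layer of width $q^{-1/(\beta+2)}$.

A spatial cutoff works there because it is invariant along the trapped direction. We instead make the cut separately along the trajectory of each wave packet. With essentially the same level and layer width, this proves Theorem 3.

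A general smooth damping can have thin zero sets inside the damped region, and dissipation gives no control there. We handle these sets using recurrence of linear flows, a non-concentration estimate, and an induction on time scales.

## 2. Quoted results and a reduction

In Sections 2–6, $\mathbb T$ is $\mathbb T^d$ or a rectangular two-torus. Functions and sets on $\mathbb T$ are identified with their periodic lifts, and $\|\cdot\|$ is the $L^2$ norm. We use four known results.

**(A) Resolvent criterion** ([AL, Proposition 2.4], based on [BT]). On $\mathbb T$ or $M$, suppose $W\ge c>0$ on an open set. Stability at rate $t^{-\alpha}$ is equivalent to
$$\|(-\Delta-q^2+iqW)^{-1}\|=O(q^{1/\alpha-1})\quad\text{as }q\to+\infty.$$

**(B) Observability** ([J, Ko, AM]; [BZ] for rectangular two-tori). For every nonempty open $\omega\subset\mathbb T$,
$$\|v\|^2\le C\int_0^1\|1_\omega e^{it\Delta}v\|^2dt .$$

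**(C) Remez inequality** [BG]. If $G\subset\mathbb R^d$ is a convex body, $E\subset G$ has positive measure, and $p$ is a polynomial of degree at most $N$, then
$$\sup_G|p|\le(4d|G|/|E|)^N\sup_E|p|.$$

**(D) Weighted extension estimate** ([CIW, Theorem 1.2] for the paraboloid; it rests on the refined decoupling of [GIOW]). Let $g\in L^2(\mathbb R^d)$ have Fourier support in $\{|\xi|\le2\}$. For all $\eta>0$, $R\ge1$ and weights $w\ge0$ on $\mathbb R^{d+1}$,
$$\int_{B_R}|e^{is\Delta}g(X)|^2w\,dX\,ds\le C_\eta R^\eta\sup_\Theta\Big(\int_\Theta w^{\frac{d+2}2}\Big)^{\frac2{d+2}}\|g\|^2 .$$
Here $\Theta$ ranges over tubes of size $R^{1/2}\times\dots\times R^{1/2}\times R$.

### The main estimate

Put
$$P=-\Delta-q^2,\qquad V=qW,\qquad \mathcal E(u)=\int_{\mathbb T}\Big(V|u|^2+\frac{|Pu|^2}{1+V}\Big).$$
Call $W\ge0$, $W\not\equiv0$, *admissible* in either of two cases:

* $W\in C^\infty(\mathbb T)$;
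* (*reflected case*) $\mathbb T=\mathbb R/L\mathbb Z\times\mathbb R/2H\mathbb Z$, and $W$ is even in $x_2$ and smooth on the closed strip $0\le x_2\le H$.

The reflected case is needed only for Theorem 2.

**Proposition 4.** *If $W$ is admissible and $\delta>0$, then for large $q$ and all $u\in H^2(\mathbb T)$,*
$$\|u\|^2\le Cq^\delta\mathcal E(u).\tag{2.1}$$

Estimate (2.1) persists when $W$ is replaced by a comparable function. It also implies the resolvent bound. Indeed, if $(P+iV)u=f$, pairing with $u$ gives $\int V|u|^2\le\|f\|\|u\|$. Hence
$$\mathcal E(u)\le2\|f\|^2+3\|f\|\|u\|,$$
and (2.1) gives $\|u\|\le Cq^\delta\|f\|$. Invertibility follows from the Fredholm alternative. By (A), the equation is stable at rate $t^{-1/(1+\delta)}$.

### Conventions

From now on $q$ is large and $K=q^\kappa$, with $\kappa>0$ small and fixed. Constants may depend on $W$ and on fixed exponents such as $\kappa$. They never depend on $q$, $u$, or the scales and levels below. The symbol $O(q^{-\infty})$ means $O(q^{-m})$ for every $m$.

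Through Section 6, fix $u\in H^2(\mathbb T)$ with $\|u\|=1$, and put
$$\varepsilon=\mathcal E(u)+q^{-1}.$$
For $\delta<1$, (2.1) follows from $\varepsilon\gtrsim q^{-\delta}$. We may therefore assume $\varepsilon\le1$. Note that $\|Pu\|^2\lesssim q\varepsilon\le q$.

Define
$$D(T)=\sup_{|t|\le T}\|e^{itP}u-u\|^2 .$$
By unitarity, the supremum can be taken over $0\le t\le T$. Also,
$$D(kT)\le k^2D(T)\quad(k\in\mathbb N),\qquad D(T)\le T^2\|Pu\|^2\lesssim T^2q\varepsilon.\tag{2.2}$$
Applying (B) on an open set where $W\ge c>0$ gives
$$1\lesssim\varepsilon+D(1)\lesssim\varepsilon+T^{-2}D(T),\qquad 0<T\le1.\tag{2.3}$$
By (2.2), $D(T)\lesssim T\varepsilon$ when $T\le1/q$. Our task is to extend this bound, with a small loss, to much longer times.

## 3. Wave packets and the proof of Theorem 3

We use the wave packet transform of [CF] with a freely evolving window, as in [KKI]. Fix a Schwartz function $\varphi$ on $\mathbb R^d$ with $\|\varphi\|=1$ and $\hat\varphi$ supported in the unit ball. For a *scale* $T\in(0,1]$, put
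$$\varphi_t=e^{it\Delta}\big[T^{-d/4}\varphi(\cdot/\sqrt T)\big].$$
The family $e^{is\Delta}\varphi$, $|s|\le3$, is bounded in Schwartz space. Therefore
$$\int_{|y|\ge K\sqrt T}|\varphi_t(y)|^2dy=O(q^{-\infty}),\qquad|t|\le3T.\tag{3.1}$$

Let $\Gamma$ be the set of pairs $\gamma=(z,\xi)$, with $z$ in a fundamental domain of $\mathbb T$ and $\xi\in\mathbb R^d$. Give it the measure $d\gamma=(2\pi)^{-d}dz\,d\xi$. Write $\gamma(t)=z+2t\xi\in\mathbb T$. For $v\in L^2(\mathbb T)$ define
$$\mathcal T_tv(\gamma)=\int_{\mathbb R^d}v(x)\,\overline{e^{ix\cdot\xi-it(|\xi|^2-q^2)}\varphi_t(x-z-2t\xi)}\,dx .$$
The function under the bar is $e^{-itP}$ applied to its value at $t=0$. Hence
$$\mathcal T_t=\mathcal T_0e^{itP},\qquad\partial_t\mathcal T_tu=i\mathcal T_tPu .\tag{3.2}$$

The modulus $|\mathcal T_tv|$ is periodic in $z$. Substitute $z'=z+2t\xi$ and apply Plancherel's theorem in $\xi$. For every bounded $w\ge0$ on $\mathbb T$, this gives
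$$\int_\Gamma w(\gamma(t))|\mathcal T_tv|^2d\gamma=\int_{\mathbb T}|v(x)|^2\int_{\mathbb R^d}w(x-y)|\varphi_t(y)|^2dy\,dx.\tag{3.3}$$
In particular, $\mathcal T_t:L^2(\mathbb T)\to L^2(\Gamma)$ is an isometry. If $X\subset\mathbb T$ is measurable and $X^+$ is its open $K\sqrt T$-neighbourhood, then (3.1) and (3.3) give
$$\int_{\{\gamma(t)\in X\}}|\mathcal T_tv|^2d\gamma\le\|1_{X^+}v\|^2+O(q^{-\infty})\|v\|^2,\qquad|t|\le3T.\tag{3.4}$$

**Proof of Theorem 3.** We first prove a one-dimensional inequality. Let $0<t_*\le T$, $F\in C^1[0,t_*]$, and let $h\ge0$ be bounded and measurable. Then
$$|F(t_*)-F(0)|^2\lesssim\int_0^{t_*}\Big(h|F|^2+\frac{|F'|^2}{h+T^{-1}}\Big)dt,\tag{3.5}$$
with an absolute constant.

Let $Y$ be the integral of the second term. On any interval $I\subset[0,t_*]$ with $\int_Ih\le1$, Cauchy–Schwarz gives $|F(s)-F(s')|^2\le2Y$. This proves (3.5) if $\int_0^{t_*}h\le1$. Otherwise, choose an initial interval $I$ with $\int_Ih=1$. Averaging against $h$ gives
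$$|F(0)|^2\le2\int_Ih|F|^2+4Y.$$
A final interval bounds $F(t_*)$ in the same way, and (3.5) follows.

By (1.3), $W$ is bounded, and it is bounded below by a positive constant on some open set. Put
$$r=q^{-1/(\beta+2)},\qquad T=(r/K)^2,\qquad w=V1_{\{V\ge2C_0/T\}}.$$
Since $qr^\beta=r^{-2}\le1/T$, condition (1.3) shows that for $\operatorname{dist}(x,y)\le r$,
$$w(y)\le2C_0V(x),\qquad1+V(x)\lesssim w(y)+T^{-1}.$$
Use packets of scale $T$. By (3.1) and (3.3), for $0\le t\le T$,
$$\int_\Gamma\Big(w(\gamma(t))|\mathcal T_tu|^2+\frac{|\mathcal T_tPu|^2}{w(\gamma(t))+T^{-1}}\Big)d\gamma\lesssim\varepsilon .$$
Apply (3.5) with $F(t)=\mathcal T_tu(\gamma)$ and $h(t)=w(\gamma(t))$, and integrate in $\gamma$. By (3.2), we get $D(T)\lesssim T\varepsilon$.

Now (2.3) gives $1\lesssim q^{2/(\beta+2)+2\kappa}\varepsilon$. Thus (2.1) holds for every $\delta>2/(\beta+2)$, which proves the theorem. ∎

## 4. Two properties of smooth dampings

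Assume from now on that $W$ is admissible. Fix $a\in(0,1/5)$ and an integer $N\ge2/a$. The exponent $\kappa\le a/2$ will be chosen later. Define
$$\Omega(\rho,\lambda)=\Big\{z\in\mathbb T:\max_{|y-z|\le\rho}V(y)\ge\lambda\Big\},\qquad\mu(\rho,\lambda)=\|1_{\Omega(\rho,\lambda)}u\|^2 .$$
Thus $\Omega(\rho,\lambda)$ is the closed $\rho$-neighbourhood of $\{V\ge\lambda\}$.

**Lemma 5 (sublevel sets).** *Let $B$ be a closed ball of radius at most $q^{-a}$, and let $1\le\lambda\le\Lambda\le\max_BV$. Then*
$$|B\cap\{V<\lambda\}|\lesssim(\lambda/\Lambda)^{1/N}|B|.\tag{4.1}$$
*Consequently there is $C_1\geq 1$ such that, for $0<\rho\le\rho'\le q^{-a}$ and $\lambda\ge1$,*
$$\Omega\big(\rho',C_1(\rho'/\rho)^{dN}\lambda\big)\subset\Omega(\rho,\lambda).\tag{4.2}$$

*Proof.* Let $p$ be the Taylor polynomial of $V$ of degree $N$ at the centre of $B$. On $B$ we have $|V-p|\le Cq^{1-a(N+1)}\le1/2$. So $\max_B|p|\ge\Lambda/2$, while $|p|\le2\lambda$ on $B\cap\{V<\lambda\}$. Now (C) gives (4.1).

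In the reflected case, apply this argument to the convex set $G$ obtained by intersecting $B$ with a closed strip $jH\le x_2\le(j+1)H$ containing its centre. The rest of $B$ reflects into $G$, so we lose only a factor $2$.

Finally, suppose $z$ belongs to the left side of (4.2) but not to the right side. Then $V<\lambda$ on $B(z,\rho)$. Applying (4.1) to $B(z,\rho')$ gives $1\lesssim C_1^{-1/N}$, which is false for large $C_1$. ∎

The next lemma says that a trajectory which meets the damping spends an appreciable fraction of its time in comparable damping. This holds at every speed and on every time scale.

**Lemma 6 (recurrence).** *There is $c_0\in(0,1)$, independent of $q$, with the following property. For all $\rho\ge0$, $\lambda\ge1$, $\tau>0$, $z\in\Omega(\rho,\lambda)$ and $\xi\in\mathbb R^d$,*
$$\big|\{s\in[-\tau,\tau]:z+2s\xi\in\Omega(\rho,c_0\lambda)\}\big|\ge\tau/K .$$

*Proof.* Put $\ell=K^{-1/(2d)}$. Fix an integer $m\ge4d/\kappa$, so that $q\ell^m\le q^{-1}$, and set $c_0=2^{-m-1}$. Choose $y$ with $|y-z|\le\rho$ and $V(y)\ge\lambda$. It suffices to bound from below the measure of
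$$G=\{s\in[-\tau,\tau]:V(y+2s\xi)\ge c_0\lambda\}.$$

Partition $\mathbb T$ into $O(\ell^{-d})$ cells of diameter at most $\ell$. For some cell, the set of $s\in[0,\tau/m]$ for which $2s\xi$ lies in that cell has measure $\gtrsim\ell^d\tau$. Translate this set by subtracting one of its elements. We obtain $E\subset[-\tau/m,\tau/m]$ with $|E|\gtrsim K^{-1/2}\tau$, such that for each $s\in E$ the vector $2s\xi$ is congruent modulo periods to some $h$ with $|h|\le\ell$.

For such $h$, the $m$-th finite difference satisfies
$$\Big|\sum_{k=0}^m(-1)^k\binom mkV(y+kh)\Big|\le Cq\ell^m\le\frac12 .$$
Since $V(y)\ge\lambda\ge1$ and $V\ge0$, some $k\in\{1,\dots,m\}$ has $V(y+kh)\ge c_0\lambda$. In the reflected case, at least one of the two segments $[y,y\pm mh]$ lies in a single closed strip. The same argument then applies with $h$ or $-h$.

In either case $E\subset\bigcup_{1\le|k|\le m}k^{-1}G$. Hence $|G|\ge|E|/(2m)\ge\tau/K$ for large $q$. ∎

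## 5. Propagation and non-concentration

**Lemma 7 (packets that meet the damping).** *Use packets of scale $T$. Let $0<\tau\le T$, $t_0\in[0,T]$, $\rho\ge0$, $\lambda\ge1$, and*
$$\mathcal B=\{\gamma:\gamma(t)\in\Omega(\rho,\lambda)\text{ for some }t\text{ with }|t-t_0|\le\tau\}.$$
*Then*
$$\int_{\mathcal B}|\mathcal T_{t_0}u|^2d\gamma\lesssim K\big[\mu(\rho+K\sqrt T,c_0\lambda)+D(\tau)\big]+O(q^{-\infty}).$$

*Proof.* By Lemma 6,
$$1_{\mathcal B}(\gamma)\le\frac K\tau\int_{|t-t_0|\le2\tau}1_{\Omega(\rho,c_0\lambda)}(\gamma(t))\,dt .$$
Multiply by $|\mathcal T_{t_0}u|^2$ and integrate in $\gamma$. Inside the time integral use
$$|\mathcal T_{t_0}u|^2\le2|\mathcal T_tu|^2+2|\mathcal T_tu-\mathcal T_{t_0}u|^2.$$
The first term is estimated by (3.4). For the second, $\|\mathcal T_tu-\mathcal T_{t_0}u\|^2\le D(2\tau)\le4D(\tau)$. ∎

We now cut the damping at a level $\Lambda$. The point of the next lemma is that $D(T/n)$ carries the factor $nK$, whereas (2.2) gives $n^2$.

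**Lemma 8 (propagation).** *Let $q^{-1}\le T\le1$ and $\Lambda\ge1$, and let $1\le n\le q$ be an integer. Put $r=K\sqrt T$. Then*
$$D(T)\lesssim T^2\Lambda\varepsilon+nK\big[\mu(2r,c_0\Lambda)+D(T/n)\big].$$

*Proof.* Use packets of scale $T$. Fix $t_*\in(0,T]$, and put $t_j=jt_*/n$ and $F_\gamma(t)=\mathcal T_tu(\gamma)$. Define
$$I(\gamma)=\int_0^{t_*}1_{\{\gamma(t)\notin\Omega(r,\Lambda)\}}|F_\gamma'(t)|\,dt .$$
On the $r$-neighbourhood of the complement of $\Omega(r,\Lambda)$ we have $V<\Lambda$. Cauchy–Schwarz, (3.2) and (3.4) therefore give
$$\int_\Gamma I^2d\gamma\le T^2\big(\|1_{\{V<\Lambda\}}Pu\|^2+O(q^{-\infty})\big)\lesssim T^2\Lambda\varepsilon.\tag{5.1}$$

Let $\mathcal B_j$ be the set of $\gamma$ that meet $\Omega(r,\Lambda)$ at some time $t$ with $|t-t_j|\le T/n$. We claim that
$$|F_\gamma(t_*)-F_\gamma(0)|^2\le3I(\gamma)^2+3\sum_{j=0}^n1_{\mathcal B_j}(\gamma)|F_\gamma(t_j)|^2.\tag{5.2}$$
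This is clear if $\gamma$ avoids $\Omega(r,\Lambda)$ during $[0,t_*]$. Otherwise, let $[t_j,t_{j+1}]$ and $[t_k,t_{k+1}]$ be the first and last subintervals during which it meets that set. Integrating $F'_\gamma$ over $[0,t_j]$ and $[t_{k+1},t_*]$ gives
$$|F_\gamma(t_*)-F_\gamma(0)|\le I(\gamma)+|F_\gamma(t_j)|+|F_\gamma(t_{k+1})|.$$
Since $\gamma\in\mathcal B_j\cap\mathcal B_{k+1}$, (5.2) follows.

Integrate (5.2) in $\gamma$. The left side becomes $\|e^{it_*P}u-u\|^2$. Estimate the right side by (5.1) and Lemma 7. The errors $O(q^{-\infty})$ are absorbed because $T^2\Lambda\varepsilon\ge q^{-3}$. ∎

It remains to bound $\mu$. Dissipation controls $u$ on $\{V\ge\lambda\}$, but we need control on a neighbourhood of that set. The following consequence of (D) provides it.

**Lemma 9 (thin sets).** *Let $q^{-2}\le\tau\le1$. Let $S\subset\mathbb T$ be measurable, with $|S\cap B|\le\sigma|B|$ for every ball $B\subset\mathbb R^d$ of radius $\sqrt\tau$. If $v\in L^2(\mathbb T)$ has all its frequencies in $\{|k|\le q^3\}$, then*
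$$\frac1\tau\int_0^\tau\|1_Se^{-itP}v\|^2dt\lesssim\big(K\sigma^{\frac2{d+2}}+O(q^{-\infty})\big)\|v\|^2 .$$

*Proof.* Put $Q=q^3$, $b=Q\tau\ge q$ and $R=Q^2\tau\le q^6$.

First let $g\in L^2(\mathbb R^d)$ have Fourier support in $\{|\xi|\le2Q\}$. Rescale by $X=Qx$, $s=Q^2t$, and apply (D) on $B_{2R}$ with $w(X,s)=1_S(X/Q)$ and $\eta=\kappa/6$. Each tube is covered by $O(R^{1/2})$ balls of radius $R^{1/2}$. Hence
$$\int_\Theta w^{(d+2)/2}=\int_\Theta w\lesssim\sigma R^{(d+2)/2}.$$
Scaling back gives
$$\int_0^\tau\int_{|x|\le b}1_S|e^{it\Delta}g|^2dx\,dt\lesssim\tau K\sigma^{\frac2{d+2}}\|g\|^2_{L^2(\mathbb R^d)}.\tag{5.3}$$

Choose $\psi\in C_c^\infty(B(0,2))$ equal to $1$ on the closed unit ball, and take
$$g=\psi(-i\nabla/Q)\big(1_{\{|x|\le10b\}}v\big).$$
Then $\|g\|^2_{L^2(\mathbb R^d)}\lesssim b^d\|v\|^2$. Also $v=\psi(-i\nabla/Q)v$.

For $0\le t\le\tau$ and $|\xi|\le2Q$ we have $|2t\xi|\le4b$. By non-stationary phase, the convolution kernel of $e^{it\Delta}\psi(-i\nabla/Q)$ is therefore $O\big(Q^d(Q|x|)^{-m}\big)$ on $|x|\ge9b$, for every $m$. It follows that
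$$e^{it\Delta}v-e^{it\Delta}g=O(q^{-\infty})\|v\|\quad\text{uniformly on }|x|\le b.$$
This ball contains $\gtrsim b^d$ disjoint fundamental domains. Divide (5.3) by $\tau b^d$ and use $e^{-itP}=e^{itq^2}e^{it\Delta}$. ∎

Set
$$A=N(3d+4).$$
It is important that $A$ does not depend on $\kappa$.

**Lemma 10 (mass near the damping).** *For $q^{-2}\le\tau\le q^{-4a}$,*
$$\mu\big(K\sqrt\tau,\,K^A/\tau\big)\lesssim D(\tau)+\tau\varepsilon .$$

*Proof.* Put $\rho=K\sqrt\tau$ and $J=\lceil3/\kappa\rceil$. For $0\le j\le J$ define
$$\rho_j=(2j+1)\rho,\qquad\lambda_j=c_0^jK^A/\tau,\qquad\mu_j=\mu(\rho_j,\lambda_j).$$
Since $J$ is fixed, $\rho_j\le q^{-a}$ and $K^{-A}\lambda_j\ge1$ for large $q$.

Fix $j<J$ and let
$$S=\Omega(\rho_j,\lambda_j)\cap\{V<K^{-A}\lambda_j\}.$$
On $\Omega(\rho_j,\lambda_j)\setminus S$ we have $V\gtrsim1/\tau$. Thus
$$\mu_j\le\|1_Su\|^2+C\tau\varepsilon.\tag{5.4}$$

*Step 1: $S$ is thin.* Suppose a ball $B$ of radius $\sqrt\tau$ meets $S$. The concentric ball of radius $\rho_{j+1}$ contains a point where $V\ge\lambda_j$. Applying (4.1) to the larger ball gives
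$$|S\cap B|\lesssim K^{d-A/N}|B|=K^{-2(d+2)}|B|.$$
So Lemma 9 applies to $S$ with constant $O(K^{-3})$.

*Step 2: decomposition of $u$.* Use packets of scale $\tau$. Let $\mathcal B$ be the set of $\gamma$ that meet $\Omega(\rho_j+\rho,\lambda_j)$ at some time $|t|\le\tau$. Let $\Pi$ be the Fourier projection onto $\{|k|\le q^2\}$. Since $\mathcal T_0^*\mathcal T_0$ is the identity, $u=v_1+v_2+v_3$, where
$$v_1=\mathcal T_0^*1_{\mathcal B}\mathcal T_0\Pi u,\qquad v_2=\mathcal T_0^*1_{\mathcal B}\mathcal T_0(1-\Pi)u,\qquad v_3=\mathcal T_0^*1_{\mathcal B^c}\mathcal T_0u .$$

For $v_2$, we have
$$\|v_2\|^2\le\|(1-\Pi)u\|^2\lesssim q^{-8}\|Pu\|^2\lesssim q^{-7}.$$

For $v_3$, note that $\operatorname{dist}(\gamma(t),S)>\rho$ whenever $\gamma\notin\mathcal B$ and $|t|\le\tau$. By (3.4), the operator $1_{\mathcal B^c}\mathcal T_t1_S$ has norm $O(q^{-\infty})$. Taking adjoints,
$$\|1_Se^{-itP}v_3\|=\|1_S\mathcal T_t^*1_{\mathcal B^c}\mathcal T_0u\|=O(q^{-\infty}).$$

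For $v_1$, note that $\mathcal T_0(e^{ik\cdot x})$ is supported in $|\xi-k|\le\tau^{-1/2}\le q$. So the frequencies of $v_1$ have size at most $q^2+2q\le q^3$. By Lemma 7,
$$\|v_1\|^2\lesssim\int_{\mathcal B}|\mathcal T_0u|^2d\gamma+q^{-7}\lesssim K\big(\mu_{j+1}+D(\tau)\big)+q^{-7}.$$

*Step 3: iteration.* These bounds and Lemma 9 give
$$\|1_Su\|^2\le2D(\tau)+\frac2\tau\int_0^\tau\|1_Se^{-itP}u\|^2dt\lesssim D(\tau)+K^{-2}\mu_{j+1}+q^{-7}.$$
Insert this in (5.4) and use $\tau\varepsilon\ge q^{-3}$. For large $q$,
$$\mu_j\le C\big(D(\tau)+\tau\varepsilon\big)+K^{-1}\mu_{j+1}.$$
Iterate from $j=0$ to $J-1$. The remainder satisfies $K^{-J}\mu_J\le q^{-3}\le\tau\varepsilon$, which proves the lemma. ∎

## 6. Proof of Proposition 4

Choose $\nu>0$ such that $1/\nu$ is an integer and
$$\nu\,(2+dN/2+A)\le a .$$
Set
$$\kappa=\nu^2,\qquad n=\lceil q^\nu\rceil,\qquad T_0=q^{-4a},\qquad Z(T)=D(T)/T.$$
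In particular $\kappa\le a/2$ and $n\le q$.

Let $q^{-1}\le T\le T_0$ and $\tau=T/n$, so that $q^{-2}\le\tau\le q^{-4a}$. Define $\Lambda$ by
$$c_0\Lambda=C_1(2\sqrt n)^{dN}K^A/\tau .$$
Since $2K\sqrt T\le q^{-a}$, inclusion (4.2) and Lemma 10 give
$$\mu(2K\sqrt T,c_0\Lambda)\le\mu(K\sqrt\tau,K^A/\tau)\lesssim D(\tau)+\tau\varepsilon .$$
Insert this in Lemma 8 and divide by $T=n\tau$:
$$Z(T)\le CK\,Z(T/n)+Cn^{1+dN/2}K^A\varepsilon.\tag{6.1}$$

Start at $T_0$ and iterate (6.1) until the scale is at most $1/q$. This takes at most $1/\nu$ steps. At the final scale, $Z\lesssim\varepsilon$ by (2.2). The number of steps is bounded independently of $q$, and $K^{1/\nu}=q^\nu$. Therefore
$$Z(T_0)\lesssim K^{1/\nu}n^{1+dN/2}K^A\varepsilon\lesssim q^{\nu(2+dN/2+A)}\varepsilon\le q^a\varepsilon .$$
By (2.3),
$$1\lesssim\varepsilon+T_0^{-1}Z(T_0)\lesssim q^{5a}\varepsilon .$$
Since $a\in(0,1/5)$ was arbitrary, Proposition 4 follows. ∎

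By Section 2, this proves the resolvent and decay statements of Theorem 1. For each fixed $\alpha<1$, the proof uses only finitely many derivatives of $W_0$.

## 7. The endpoint, and partially rectangular domains

**Failure of the rate $t^{-1}$.** Let $d\ge2$. Let $W=W(x_1)\ge0$ be smooth and vanish exactly for $x_1\in[0,1]$. Put $\phi(x_1)=1_{[0,1]}(x_1)\sin\pi x_1$ and $q_n=(n^2+\pi^2)^{1/2}$.

Suppose the rate $t^{-1}$ holds. By (A), the resolvents at $q_n$ are uniformly bounded for large $n$. Apply them to $\phi(x_1)e^{inx_2}$. By translation invariance in the other variables, the solutions have the form $v_n(x_1)e^{inx_2}$, where $v_n$ is bounded in $L^2$ and
$$-v_n''-\pi^2v_n+iq_nWv_n=\phi .$$
Pairing with $v_n$ shows that $v_n$ is bounded in $H^1$ and that $\int W|v_n|^2\to0$. A weak subsequential limit $v$ therefore vanishes outside $[0,1]$. Thus $v\in H^1_0(0,1)$, and $-v''-\pi^2v=\phi$ on $(0,1)$. Pairing with $\phi$ gives $\|\phi\|^2=0$, a contradiction. This completes the proof of Theorem 1. ∎

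**Proof of Theorem 2.** Choose small $\eta,c>0$ such that $W\ge c$ on $M\setminus\mathcal R$ and on
$$U=\{x\in\mathcal R:x_1<3\eta\text{ or }x_1>L-3\eta\}.$$
Take $\chi(x_1)\in C_c^\infty((\eta,L-\eta))$ with $0\le\chi\le1$ and $\chi=1$ on $[2\eta,L-2\eta]$.

Let $u\in H^2(M)\cap H_0^1(M)$ solve $(P+iqW)u=f$, and put $b=\|f\|\|u\|$. Pairing with $u$ gives
$$q\int_MW|u|^2\le b,\qquad\text{hence}\qquad\|u\|^2_{L^2(U\cup(M\setminus\mathcal R))}\lesssim b/q.\tag{7.1}$$
Choose a real $\theta(x_1)\in C_c^\infty\big((0,3\eta)\cup(L-3\eta,L)\big)$ equal to $1$ on $\operatorname{supp}\chi'$. Pair the equation with $\theta^2u$ on $\mathcal R$ and take real parts:
$$\|\theta\nabla u\|^2_{L^2(\mathcal R)}\lesssim q^2\|u\|^2_{L^2(U)}+b\lesssim qb.\tag{7.2}$$

On $\mathcal R$, put $v=\chi u$ and $\widetilde W=\chi W+1-\chi$. Then $\widetilde W$ is comparable to $W$ on $\mathcal R$. Extend $v$ oddly and $\widetilde W$ evenly in $x_2$ to $\mathbb T=\mathbb R/L\mathbb Z\times\mathbb R/2H\mathbb Z$. The Dirichlet condition gives $v\in H^2(\mathbb T)$, and $\widetilde W$ is admissible.

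On $\mathcal R$,
$$Pv=\chi f-iqWv-2\chi'\partial_1u-\chi''u .$$
The last two terms are supported where $q\widetilde W\gtrsim q$. So (7.1) and (7.2) give $\mathcal E(v)\lesssim\|f\|^2+b$, where $\mathcal E$ is formed with $\widetilde W$. By Proposition 4 and (7.1),
$$\|u\|^2\lesssim\|v\|^2+b/q\lesssim q^\delta\big(\|f\|^2+\|f\|\|u\|\big).$$
Hence $\|u\|\lesssim q^\delta\|f\|$ for every $\delta>0$. The Fredholm alternative and (A) finish the proof. ∎
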